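\documentclass[11pt]{amsart}
\usepackage[margin=1.02in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,microtype}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\1}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\sgn}{sgn}
\title[Chowla's cosine problem]{A Short Proof of the Quarter-Power Bound\\ for Chowla's Cosine Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 42A05; Secondary 11B30, 42A50}
\keywords{Chowla's cosine problem, Fourier idempotents, entropy, spectral gap, conjugate function}

\begin{document}
\begin{abstract}
We give a short, self-contained proof of Shankar's bound
\[
 -\min_{x\in\T}\sum_{s\in S}\cos(2\pi sx)
 \gg \left(\frac{N}{\log(2N)}\right)^{1/4}
\]
for sets $S$ of $N$ positive integers, including its finer form in
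terms of the negative part of the sum. An entropy estimate shows that
a function on $\T^2$ built from the sum is almost invariant under a
reflection. A count of signs then forces that function to be almost
constant. No partition of the circle and no boundary estimate is needed.
Applied to the conjugate sine sum, the same entropy estimate raises
the lower bound to $N^{1/3}/\log(2N)$.
\end{abstract}
\maketitle

\section{Introduction}

Chowla's cosine problem asks how small
\[
 K(S)=-\min_{x\in\T}\sum_{s\in S}\cos(2\pi sx)
\]
can be when $S$ is a set of $N\ge1$ positive integers. The conjectured
order is $N^{1/2}$ \cite{Chowla}. Work of Bourgain \cite{Bourgain} and
Ruzsa \cite{Ruzsa} gave $K(S)\ge\exp(c\sqrt{\log N})$ for large $N$.
Polynomial bounds were found independently by Jin, Milojevi\'c, Tomon
and Zhang \cite{JMTZ} and by Bedert \cite{Bedert}, whose exponents are
$1/10-o(1)$ and $1/5-o(1)$. Yip \cite{Yip} sharpened the first method,
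and Shankar \cite{Fifth} removed the $o(1)$ from the second.
Bu et al.\ \cite{Bu} reached the exponent $1/4$ for frequencies of size
$O(N)$. Shankar \cite{Quarter} then reached it for all sets, up to a
logarithm. Our purpose is to give a simpler proof of that theorem.

Throughout, $A\subset\Z\setminus\{0\}$ is a finite symmetric set of size
$n>0$, and $K$ is a number such that
\[
 F=\sum_{a\in A}e_a\ge-K,\qquad\text{where } e_j(x)=\exp(2\pi ijx).
\]
Integrals, norms, convolutions and the coefficients
$\widehat f(j)=\int fe_{-j}$ refer to Lebesgue measure on
$\T=\mathbb R/\Z$. Implied constants are absolute. Put
\[
 W=\max(-F,0),\qquad \ell=\int W,\qquad D=\|W\|_2^2+\|W*W\|_2^2 .
\]
Since $\widehat F=\1_A$, we have $F*F=F$ and $2\ell=\|F\|_1\ge1$.
Also $\ell\le K$, and $1\le\|K+F\|_1=K$.

\begin{theorem}[Negative-part bound {\cite[Theorem~1.1]{Quarter}}]\label{thm:main}
With this notation,
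\[
 n\ll D\log(2K)\ll K\ell^3\log(2K)\ll K^4\log(2K).
\]
Hence every set $S$ of $N\ge1$ positive integers has
$K(S)\gg(N/\log(2N))^{1/4}$.
\end{theorem}

The proof in \cite{Quarter} compares the rows of a Markov kernel level
by level, partitions the circle into pieces of bounded mean, rounds the
Fourier coefficients of each piece, and applies a robust version of
Bedert's boundary estimate. We replace all four steps by a comparison of
$q(x+y)$ with $q(x-y)$, where $q=1+|F|$.
Lemma~\ref{lem:reflection} bounds their weighted distance from above and
Lemma~\ref{lem:signs} bounds it from below. The proof uses nothing deeper
than Parseval's identity and the Cauchy--Schwarz inequality, and it is
complete at the end of Section~\ref{sec:main}.

Several ingredients come from earlier work. From \cite{Quarter} we keep
the measure on additive triples, the use of idempotence to show that
averaging against it changes little, and the expansion of the error in
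the coefficients of $W$. The inequality $|F|\le|F|*|F|$ is used by
Bedert \cite{Bedert}. Our comparison is an analogue on the circle of his
comparison of $\1_A(a+t)$ with $\1_A(a-t)$. The passage from square
roots to logarithms in Lemma~\ref{lem:reflection} is standard for
Dirichlet forms \cite{DSC}. Lemma~\ref{lem:signs} is an instance of the
spectral gap of $\mathrm{GL}_2(\Z)$ on $\T^2$ that underlies the
expanders of Margulis \cite{Margulis} and Gabber and Galil \cite{GG};
see also \cite{Lee}. Its count of signs parallels the total-boundary
identity \cite[Lemma~3.1]{Fifth}.

A second application of Lemma~\ref{lem:reflection} improves the exponent.

\begin{theorem}[Cube-root bound]\label{thm:cube}
We have
\[
 n\ll K^2\ell\log^3(2K)\ll K^3\log^3(2K).
\]
Hence every set $S$ of $N\ge1$ positive integers has
$K(S)\gg N^{1/3}/\log(2N)$.
\end{theorem}

This bound appears to be new. It implies $n\ll K^4$ for every $A$,
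which \cite[Theorem~1.3]{Quarter} obtains under conditions on the number
of additive triples. Its proof, in Section~\ref{sec:cube}, quotes
M.~Riesz's theorem on conjugate functions. The proof of
Theorem~\ref{thm:main} does not depend on it.

\section{A reflection estimate from the triple measure}

Let $q:\T\to[1,M]$ be continuous and even, and put
\[
 C=q*q,\qquad b=C-q.
\]
On the triples $(x,y,z)\in\T^3$ with $x+y+z=0$, consider the measure
\[
 \dd\mu=q(x)q(y)q(z)\dd x\dd y .
\]
It is unchanged by permuting the three coordinates or by negating all of
them. Its marginal in $x$ has density $qC$.

\begin{lemma}[Reflection estimate]\label{lem:reflection}
Suppose that $b\ge0$. If $u:\T\to[1,M]$ is continuous and $q*u\ge u$,
then
\[
 \int q(x)\Bigl(\sqrt{u(x)}-\sqrt{u(-x)}\Bigr)^2\dd x
 \le 9\log M\int bu .
\]
\end{lemma}

\begin{proof}
Put $\psi=u/q$ and $s=\sqrt\psi$, and call the left side $I$.
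Since $q$ is even and $q\le C$,
\[
 I=\int q(x)^2\bigl(s(x)-s(-x)\bigr)^2\dd x
 \le\int\bigl(s(x)-s(-x)\bigr)^2\dd\mu .
\]
We pass from $x$ to $-x$ in three steps:
\[
 s(x)-s(-x)=\bigl[s(x)-s(-y)\bigr]+\bigl[s(-y)-s(z)\bigr]
 +\bigl[s(z)-s(-x)\bigr].
\]
By permutation invariance the three brackets have the same norm in
$L^2(\mu)$. Therefore
\[
 I\le9\int\bigl(s(x)-s(-y)\bigr)^2\dd\mu .
\]
For $\alpha,\beta>0$, Cauchy--Schwarz applied to
$\int_\beta^\alpha t^{-1/2}\dd t$ gives
$4(\sqrt\alpha-\sqrt\beta)^2\le(\alpha-\beta)(\log\alpha-\log\beta)$.
We use this inequality, then the symmetry $(x,y)\mapsto(-y,-x)$ of
$\mu$, and then integrate in $y$:
\begin{align*}
 I&\le\frac94\int\bigl(\psi(x)-\psi(-y)\bigr)
       \bigl(\log\psi(x)-\log\psi(-y)\bigr)\dd\mu\\
  &=\frac92\int\bigl(\psi(x)-\psi(-y)\bigr)\log\psi(x)\dd\mu
   =\frac92\int\bigl(Cu-q\,(q*u)\bigr)\log\psi .
\end{align*}
Now $Cu-q\,(q*u)$ is the difference of the nonnegative functions $bu$
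and $q\,(q*u-u)$. These have the same integral, because
$\int q\,(q*u)=\int Cu$ for even $q$. So the difference has $L^1$ norm
at most $2\int bu$. Since $|\log\psi|\le\log M$, the lemma follows.
\end{proof}

\section{Fourier signs on the two-torus}

The opposite inequality needs no hypothesis on $b$. It is the step that
uses the ordering of the integers.

\begin{lemma}[Sign count]\label{lem:signs}
For every continuous, even, nonnegative function $q$ on $\T$,
\[
 \int q\,(q*q)\le\left(\int q\right)^3
 +9\iint q(x)q(y)\Bigl(\sqrt{q(x+y)}-\sqrt{q(x-y)}\Bigr)^2\dd x\dd y .
\]
\end{lemma}

\begin{proof}
Put $\Theta(x,y)=\sqrt{q(x)q(y)q(x+y)}$ and $\Theta'(x,y)=\Theta(x,-y)$.
The double integral in the statement is $\|\Theta-\Theta'\|_2^2$.
Let $\theta$ and $\theta'$ be the Fourier coefficients of $\Theta$ and
$\Theta'$ on $\T^2$, and let $V=\sum_{(j,k)\ne(0,0)}|\theta(j,k)|^2$.
By Parseval and Cauchy--Schwarz,
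\[
 \int q\,(q*q)-V=\left(\iint\Theta\right)^2
 \le\iint q(x)q(y)\dd x\dd y\iint q(x+y)\dd x\dd y
 =\left(\int q\right)^3 .
\]
It remains to prove that $V\le9\|\Theta-\Theta'\|_2^2$.

The symmetry $\Theta(x,y)=\Theta(y,-x-y)$ gives
\[
 \theta(j,k)=\theta(k-j,-j)=\theta(-k,j-k).
\]
The products of the two coordinates at these three points are $jk$,
$j(j-k)$ and $k(k-j)$. For $(j,k)\ne(0,0)$ they satisfy
\[
 \sgn(jk)+\sgn\bigl(j(j-k)\bigr)+\sgn\bigl(k(k-j)\bigr)=1,
\]
where $\sgn0=0$. Indeed, the signs are $1,1,-1$ in some order if
$0,j,k$ are distinct, and $1,0,0$ in some order if exactly two of them
coincide. Multiplying by $|\theta(j,k)|^2$ and summing, we get
\[
 \sum_{j,k}\sgn(jk)\,|\theta(j,k)|^2=\frac V3 .
\]
Since $\theta'(j,k)=\theta(j,-k)$, the same sum for $\theta'$ equals
$-V/3$. Subtracting and applying Cauchy--Schwarz and Parseval,
\[
 \frac{2V}3\le\sum_{(j,k)\ne(0,0)}|\theta-\theta'|\,
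 \bigl(|\theta|+|\theta'|\bigr)
 \le2\sqrt V\,\|\Theta-\Theta'\|_2 .\qedhere
\]
\end{proof}

\section{The absolute value of the Fourier sum}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $q=1+|F|$ and $M=n+1$. Then
\[
 C\ge1+|F|*|F|\ge1+|F*F|=q,
\]
so $b\ge0$. For fixed $y$, the translate $u(x)=q(x+y)$ therefore
satisfies $q*u\ge u$, and $u(-x)=q(x-y)$. Lemma~\ref{lem:reflection}
gives
\[
 \int q(x)\Bigl(\sqrt{q(x+y)}-\sqrt{q(x-y)}\Bigr)^2\dd x
 \le9\log(n+1)\int b(x)q(x+y)\dd x .
\]
Multiply by $q(y)$, integrate in $y$, and insert the result in
Lemma~\ref{lem:signs}. As $n=\int F^2\le\int q^2\le\int qC$, we obtain
\begin{equation}\label{eq:master}
 n\le\left(\int q\right)^3+81\log(n+1)\int bC .
\end{equation}

We check that both $(\int q)^3$ and $\int bC$ are $O(D)$.
Since $q=F+1+2W$, we can write $\widehat q(j)=\1_A(j)+v_j$, where
$v_j=2\widehat W(j)$ for $j\ne0$ and $v_0=1+2\ell\le4\ell=4\widehat W(0)$.
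The $v_j$ are real because $W$ is even. By Parseval,
\[
 \sum_j(v_j^2+v_j^4)\ll D,\qquad
 \sum_{j\in A}v_j=2\int FW=-2\|W\|_2^2\le0 .
\]
Using $|v|^3\le(v^2+v^4)/2$, we find $(\int q)^3=v_0^3\ll D$ and
\begin{align*}
 \int bC=\sum_j\bigl(\widehat q(j)^4-\widehat q(j)^3\bigr)
 &=\sum_{j\in A}v_j(1+v_j)^3+\sum_{j\notin A}(v_j^4-v_j^3)\\
 &\le\sum_{j\in A}v_j+5\sum_j(v_j^2+v_j^4)\ll D .
\end{align*}
Thus \eqref{eq:master} yields $n\ll D\log(2n)$.

Finally, $\|W*W\|_2\le\ell\|W\|_2$ and $\|W\|_2^2\le K\ell$, while
$1/2\le\ell\le K$. Hence $D\le5K\ell^3\le5K^4$, and so
$n\ll K^4\log(2n)$. This forces $n\ll K^8$, so that
$\log(2n)\ll\log(2K)$, and the chain of inequalities in the theorem
follows. The bound on $K(S)$ is the inequality $n\ll K^4\log(2n)$ for
$A=S\cup(-S)$, $n=2N$ and $K=2K(S)$.
\end{proof}

\section{A refinement by the conjugate function}\label{sec:cube}

The conjugate of a real trigonometric polynomial $f$ is
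$\widetilde f=-i\sum_j\sgn(j)\widehat f(j)e_j$. M.~Riesz's theorem
\cite{Riesz} states that
$\|\widetilde f\|_p\ll(p-1)^{-1}\|f\|_p$ for $1<p\le2$; the sharp
constant is $\tan(\pi/(2p))$ \cite{Pichorides}. Put $L=\log(2n)$, which
exceeds $1$ because $n\ge2$. Taking $p=1+1/L$ and using
$\|f\|_p\le\|f\|_1^{1/p}\|f\|_\infty^{1-1/p}$, we obtain
\begin{equation}\label{eq:riesz}
 \|\widetilde f\|_1\ll L\|f\|_1
 \qquad\text{whenever }\|f\|_1\ge1\text{ and }\|f\|_\infty\le n^2 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:cube}]
We may take $K=-\min F$, so that $K\le n$. Let
\[
 h=\widetilde F=2\sum_{a\in A,\ a>0}\sin(2\pi ax),\qquad
 q=K+1+F,\qquad u=1+h^+,
\]
where $h^+=\max(h,0)$. Both $q$ and $u$ take values in $[1,2n+1]$,
and $b=q*q-q$ is the positive constant $K(K+1)$. Since $\widehat q=1$
on $A$, we have $q*h=h$. As $q$ is positive, it follows that
$q*h^+\ge h^+$, and hence $q*u\ge u$. Because $h$ is odd, the values
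$u(x)$ and $u(-x)$ are $1$ and $1+|h(x)|$ in some order.
Lemma~\ref{lem:reflection} therefore gives
\[
 \int q\Bigl(\sqrt{1+|h|}-1\Bigr)^2\ll K^2L\,(1+\|h\|_1).
\]
Now $t\le1+2(\sqrt{1+t}-1)^2$ for $t\ge0$. Also $|F|\le q+K$,
$\int q=K+1$ and $\|h\|_1\ge1$. Consequently
\begin{equation}\label{eq:product}
 \|Fh\|_1\le\int q|h|+K\|h\|_1\ll K^2L\|h\|_1\ll K^2L^2\ell,
\end{equation}
where the last step is \eqref{eq:riesz} for $f=F$.

For a lower bound we use the classical device of squaring $F+ih$.
This polynomial has only positive frequencies, and hence so does
$-i(F+ih)^2=2Fh+i(h^2-F^2)$. Thus $h^2-F^2$ is the conjugate of $2Fh$.
The polynomial $Fh$ is bounded by $n^2$. Its coefficient at $2\max A$
has modulus one, so $\|Fh\|_1\ge1$ and \eqref{eq:riesz} applies to it.
Separating the cases $|F|\le|h|$ and $|F|>|h|$ shows that
$F^2\le|h^2-F^2|+|Fh|$. Therefore, by \eqref{eq:riesz} and
\eqref{eq:product},
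\[
 n=\int F^2\le\|h^2-F^2\|_1+\|Fh\|_1\ll L\|Fh\|_1\ll K^2\ell L^3 .
\]
The first assertion follows from $\ell\le K$ and the bound
$L\ll\log(2K)$ of Section~\ref{sec:main}. For the second, take
$A=S\cup(-S)$ and $K=2K(S)$ in $n\ll K^3L^3$.
\end{proof}

\end{document}
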